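\documentclass[12pt,oneside]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Random sections of arbitrary sets]{Random sections of arbitrary sets and\\ the power of Gaussian information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a random subspace of codimension $n$ meets a given compact subset $T$ of the unit sphere of $\R^m$. Neither convexity nor regularity is assumed. Up to absolute constants, the critical codimension is the smallest $n$ with
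\[
 \inf\Big\{\sum_i \Big(\frac{w(A_i)}{\sqrt n}\Big)^{n} \colon T\subseteq\bigcup_i A_i\Big\}\le 1,
\]
where $w$ is the Gaussian width. Thus Gordon's escape theorem has a converse for every set, once it is combined with a union bound. We also show that every monotone property of a random subspace has a phase transition of width $O(\sqrt n)$. As a consequence, we obtain up to an absolute constant the number of Gaussian measurements that is needed for a given worst case accuracy, for every continuous problem on every compact class of inputs in $\R^m$. The proofs use optimal transport, a Frostman lemma for the Gaussian width, and a comparison between the resampling of one measurement and Gaussian noise.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $T$ be a compact subset of the unit sphere of $\R^m$ and let $E_n$ be a random subspace of codimension $n$. How large must $n$ be for $E_n$ to miss $T$? And how abruptly does the probability of an intersection drop as $n$ grows?

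There are two classical answers to the first question. Gordon \cite{Go88} proved that $E_n$ is likely to miss $T$ as soon as $n$ is somewhat larger than $w(T)^2$, where
\[
 w(T)=\E\sup_{x\in T}\ip gx
\]
is the Gaussian width. This is sharp if $T$ is spherically convex, as shown by Stojnic \cite{St13} and by Amelunxen, Lotz, McCoy and Tropp \cite{ALMT14}, see also \cite{OT18}. It is far from sharp in general, since a finite set may have a large width. The other answer goes back to Marstrand, Kaufman and Mattila, see \cite{Ma95}. The probability of an intersection is zero if $n$ is larger than the Hausdorff dimension of $T$, and positive if $n$ is smaller. This does not tell us whether it is close to one or exponentially small.

We show that the general answer is given by a Hausdorff content in which the diameter is replaced by the Gaussian width. Let $D(T)$ be the smallest $n\in\N$ such that
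\[
 \inf\Big\{\Big(\sum_i w(A_i)^n\Big)^{1/n}\colon T\subseteq\bigcup_iA_i\Big\}\le\sqrt n .
\]
We prove that, with absolute constants $c,C>0$,
\[
 \PP[E_n\cap T\ne\emptyset]\quad
 \begin{cases}
  \ \ge 1-e^{-cD(T)} & \text{if } n\le c\,D(T),\\[1mm]
  \ \le e^{-n} & \text{if } n\ge C\,D(T).
 \end{cases}
\]
The main point is the first line. It produces an exact intersection point in a set that may be totally disconnected, and its constants do not depend on $m$.

For the second question, we prove that the probability always drops from almost one to almost zero within $O(\sqrt{D(T)})$ steps. For convex cones this is the phase transition of \cite{ALMT14}, which was derived from the concentration of conic intrinsic volumes. It turns out that convexity plays no role. The same transition takes place for every property of subspaces that is preserved when the subspace is enlarged.

\medskip

These questions are motivated by the study of random information. Hinrichs, Krieg, Novak, Prochno and Ullrich \cite{HKNPU21} asked how well an unknown element of a class $F$ can be recovered, in the worst case, from $n$ independent Gaussian measurements. They treated ellipsoids and the Euclidean norm. Subsequent work covers $\ell_p$-ellipsoids \cite{HPS23,GLTV26}. For the Euclidean radius of random sections of general convex bodies, a subject that goes back to Giannopoulos and Milman \cite{GM97}, new estimates were recently given by Gu\'edon, Litvak, Tatarko and Vritsiou \cite{GLTV26} and by Mourtada \cite{Mo26}. We refer to \cite{KU26,SU23} for surveys on random information.

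Many input classes of current interest, such as ranges of neural networks or sets of low rank tensors, are not convex, and the quantity to be computed need not depend linearly on the input. In any such problem, the measurements fail precisely if their kernel contains the difference of two inputs whose solutions are far apart. Our results therefore give the required number of Gaussian measurements for all these problems at once, up to an absolute constant.

\begin{rem}
The first result says that a union bound always explains why a random subspace misses a set. It is an analogue of the expectation threshold theorem for random subsets of a finite set, which was conjectured by Kahn and Kalai and proved by Park and Pham \cite{PP24}, after the fractional version in \cite{FKNP21}. In contrast to that theorem, no logarithm is lost here. The second result is an analogue of the sharp threshold theorems of Friedgut and Kalai \cite{FK96} for graphs and of Rossman \cite{Ro20} for subspaces over finite fields. Our proofs do not use these results.
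\end{rem}

Section~\ref{sec:results} contains the precise statements. The critical codimension is determined in Theorem~\ref{thm:main}, the phase transition is Theorem~\ref{thm:transition}, and the consequences for random information are Corollaries~\ref{cor:info} and~\ref{cor:comparison}. All of them are proved in Section~\ref{sec:proofs}. In Section~\ref{sec:linear} we give a simpler argument for linear problems, which loses a constant factor in the accuracy.

\section{Problem and results}\label{sec:results}

\noindent
We write $|\cdot|$ for the Euclidean norm and $B(x,r)$ for closed Euclidean balls. The letters $c,C$ denote positive absolute constants, whose values may change from line to line. Let $G_n\in\R^{n\times m}$ have independent standard Gaussian entries, and put $E_n=\ker G_n$ and $E_0=\R^m$. For $n\le m$, the space $E_n$ is uniformly distributed among the subspaces of codimension $n$. For a nonempty compact set $T\subseteq\Sph^{m-1}$ we study the \emph{critical codimension}
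\[
 n_*(T)=\min\big\{n\in\N\colon \PP[E_n\cap T\neq\emptyset]\le 1/2\big\}.
\]

The Gaussian width of a bounded set $A\subseteq\R^m$ is $w(A)=\E\sup_{x\in A}\ip gx$, where $g$ is a standard Gaussian vector and $w(\emptyset)=0$. It is invariant under translations and vanishes on single points. We put
\[
 w_n(T)=\inf\Big(\sum_i w(A_i)^n\Big)^{1/n}
 \qquad\text{and}\qquad
 D(T)=\min\big\{n\in\N\colon w_n(T)\le\sqrt n\big\},
\]
where the infimum runs over all finite or countable covers $(A_i)$ of $T$. The numbers $w_n(T)$ are non-increasing in $n$. We call $D(T)$ the \emph{Gaussian dimension} of $T$.

\begin{thm}\label{thm:main}
For all $m\in\N$ and every nonempty compact set $T\subseteq\Sph^{m-1}$, we have
\[
 c\,D(T)\,\le\, n_*(T)\,\le\, C\,D(T).
\]
Moreover, $\PP[E_n\cap T\ne\emptyset]$ is at least $1-e^{-cD(T)}$ for $n\le cD(T)$, and at most $(CD(T)/n)^{n/4}$ for all $n\in\N$.
\end{thm}

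The cover by a single set gives $D(T)\le 1+w(T)^2$, which is Gordon's bound. Since $w(A)\le\sqrt m\diam A$, we also have $D(T)\le 1+\dim_HT$. Neither bound is sharp in general. The union of a fine finite net of the sphere and a tiny cap has $w(T)^2\asymp m$ and $\dim_HT=m-1$, but $D(T)=1$. The width cannot be replaced by the diameter either, since a cap of radius $r\in[m^{-1/2},1]$ has a critical codimension of order $r^2m$.

For the second theorem, we call a family $\mathcal P$ of subspaces of $\R^m$ a \emph{monotone property} if it contains $\R^m$ but not $\{0\}$, if $E\in\mathcal P$ and $E\subseteq E'$ imply $E'\in\mathcal P$, and if the matrices of each size with kernel in $\mathcal P$ form a Borel set. The subspaces that meet $T$ are an example.

\begin{thm}\label{thm:transition}
Let $\mathcal P$ be a monotone property and let $n_*$ be the smallest $n$ with $\PP[E_n\in\mathcal P]\le1/2$. Then
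\begin{align*}
 \PP[E_n\in\mathcal P]&\le\exp\big(-c(\sqrt n-\sqrt{n_*})^2\big) \qquad\text{for } n\ge n_*,\\
 \PP[E_n\notin\mathcal P]&\le\exp\big(-c(\sqrt n-\sqrt{n_*})^2\big) \qquad\text{for } n< n_*.
\end{align*}
\end{thm}

The transition thus takes place in a window of width $O(\sqrt{n_*})$. This is optimal. By Wendel's formula \cite{We62}, the probability that $E_n$ contains a nonzero vector of the positive orthant is the probability of at least $n$ heads in $m-1$ fair coin tosses.

\medskip

We turn to random information. Let $F\subseteq\R^m$ be compact and let $S$ be a continuous mapping from $F$ to a metric space $(Y,d)$. We want to approximate $S(x)$ for $x\in F$ from the data $Nx$, where $N\in\R^{n\times m}$. The \emph{diameter of information} is
\[
 \diam(N)=\max\big\{d(S(x),S(x'))\colon x,x'\in F,\ Nx=Nx'\big\}.
\]
The smallest worst case error of any algorithm based on $N$ lies between $\diam(N)/2$ and $\diam(N)$. For $0<\eps\le\diam S(F)$, let $n(\eps)$ be the smallest $n$ such that $\diam(G_n)<\eps$ holds with probability at least $1/2$, and let
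\[
 T_\eps=\Big\{\frac{x-x'}{|x-x'|}\colon x,x'\in F,\ d(S(x),S(x'))\ge\eps\Big\}.
\]

\begin{cor}\label{cor:info}
For all $F$, $S$ and $\eps$ as above, we have
\[
 c\,D(T_\eps)\,\le\, n(\eps)\,\le\, C\,D(T_\eps).
\]
With probability at least $1-\exp(-c(\sqrt n-\sqrt{n(\eps)})^2)$, we have $\diam(G_n)<\eps$ if $n\ge n(\eps)$, and $\diam(G_n)\ge\eps$ if $n<n(\eps)$.
\end{cor}

Note that the same $\eps$ appears on both sides. Theorem~\ref{thm:main} also implies statements in which the Gaussian dimension does not appear. We call a random matrix \emph{$\beta$-regular} if its rows $X_i$ are independent and, for every unit vector $x$, the variable $\ip{X_i}x$ has second moment one, has a density bounded by $\beta$, and satisfies $\E\exp(\ip{X_i}x^2/\beta^2)\le2$. Gaussian matrices are $2$-regular.

\begin{cor}\label{cor:comparison}
\leavevmode
\begin{enumerate}
\item[(a)] If $T'\subseteq\Sph^{m'-1}$ is the image of $T$ under an $L$-Lipschitz mapping with $L\ge1$, then $n_*(T')\le CL^2\,n_*(T)$.
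\item[(b)] If $X\in\R^{n\times m}$ is $\beta$-regular and $n\ge C_\beta\, n(\eps)$, then $\diam(X)<\eps$ holds with probability at least $1-e^{-n}$. The constant $C_\beta$ depends only on $\beta$.
\end{enumerate}
\end{cor}

By (a), the critical codimension is, up to constants, a bi-Lipschitz invariant of the metric space $T$. By (b), every problem that can be solved with $n$ Gaussian measurements can be solved with $O(n)$ measurements from any regular ensemble.

\section{The Proofs}\label{sec:proofs}

\noindent
We use the following known results. Here, $g$ is a standard Gaussian vector with law $\gamma$. A pair $g,g'$ is called $\rho$-correlated if $g'=\rho g+\sqrt{1-\rho^2}\,g''$ with an independent copy $g''$ of~$g$.

\begin{itemize}
\item \emph{Gaussian concentration} \cite{Ve18,Le01}. If $\Psi$ is $r$-Lipschitz, then $\E e^{\lambda(\Psi(g)-\E\Psi(g))}\le e^{\lambda^2r^2/2}$ for all $\lambda\in\R$. A deviation by $t$ in a given direction thus has probability at most $e^{-t^2/(2r^2)}$.
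\item \emph{Sudakov's inequality} \cite{Ve18}. For $N\in\N$, every bounded set $A$ is a union of at most $2^N$ sets of diameter at most $Cw(A)/\sqrt N$.
\item \emph{Matrix deviation} \cite{LMPV17}. If $X\in\R^{n\times m}$ is $\beta$-regular, $A\subseteq B(0,r)$ and $\lambda\ge1$, then $\sup_{x\in A}|Xx|\le r\sqrt n+C_\beta(w(A)+\lambda r)$ with probability at least $1-2e^{-\lambda^2}$.
\item \emph{Borell's inequality} \cite{Bo85}. Let $g,g'$ be $\rho$-correlated with $\rho\in[0,1]$. Among all Borel sets $A$ with given $\gamma(A)$, half-spaces minimize $\PP[g\in A,\,g'\notin A]$.
\item \emph{Hypercontractivity} \cite{Ne73}. If $g,g'$ are $\rho$-correlated with $|\rho|\le1/2$, then $\PP[g,g'\in A]\le\gamma(A)^{4/3}$.
\item \emph{Brenier's theorem} \cite{Br91,Mc95}. For every compactly supported probability measure $\mu$ on $\R^m$, there is a convex function $\varphi\colon\R^m\to\R$ such that $\nabla\varphi(g)$ has law $\mu$.
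\end{itemize}

We also need some elementary facts. A ball of radius $\eta\sqrt k$ in $\R^k$ has volume at most $(C\eta)^k$. If $u$ is uniformly distributed on $\Sph^{k-1}$ with $k\ge3$ and $V$ is a subspace of dimension at most two, then
\begin{equation}\label{eq:plane}
 \PP[\dist(u,V)\le\eta]\le\eta^{k-2}.
\end{equation}
Finally, the moments of a coordinate $u_1$ are bounded by those of a centered Gaussian variable of variance $1/k$. Hence
\begin{equation}\label{eq:sphere}
 \PP[|u_1|>t]\le2e^{-kt^2/2}\qquad\text{and}\qquad \E e^{\lambda u_1^2}\le2\quad\text{for } \lambda\le k/4.
\end{equation}

\subsection{The Upper Bound}

This is the easy direction. We prove it for all regular matrices.

\begin{prop}\label{prop:upper}
If $X\in\R^{n\times m}$ is $\beta$-regular, then
\[
 \PP[\ker X\cap T\ne\emptyset]\le\big(C_\beta D(T)/n\big)^{n/4}.
\]
\end{prop}

\begin{proof}
Let $A\subseteq\Sph^{m-1}$ be closed and put $t=w(A)/\sqrt n$. We claim that
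\begin{equation}\label{eq:one-set}
 \PP[\ker X\cap A\ne\emptyset]\le(C_\beta t)^{n/2}.
\end{equation}
If $t=0$, then $A$ has at most one point and the probability is zero. So we may assume $0<t\le1$. We split $A$ into $2^n$ pieces of diameter at most $Ct$. Consider one piece $A'$ and a point $x_0\in A'$. The matrix deviation inequality with $\lambda=\sqrt{n/t}$ shows that
\[
 \sup_{x\in A'}|X(x-x_0)|\le C_\beta\sqrt{tn},
\]
except with probability $2e^{-n/t}\le2t^n$. If this holds and $\ker X$ meets $A'$, then $|Xx_0|\le C_\beta\sqrt{tn}$. The density of $Xx_0$ is bounded by $\beta^n$, so the last event has probability at most $(C_\beta t)^{n/2}$. Summing over the pieces gives \eqref{eq:one-set}.

Put $D=D(T)$. We may assume $n\ge2D$. Closures do not change the width, and so every cover of $T$ by subsets $A_i$ satisfies
\[
 \PP[\ker X\cap T\ne\emptyset]\le\Big(\frac{C_\beta}{\sqrt n}\Big)^{n/2}\sum_iw(A_i)^{n/2}
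 \le\bigg(\frac{C_\beta}{\sqrt n}\Big(\sum_iw(A_i)^D\Big)^{1/D}\bigg)^{n/2}.
\]
It remains to take the infimum and to use $w_D(T)\le\sqrt D$.
\end{proof}

\subsection{The Phase Transition}

We prove Theorem~\ref{thm:transition} next, because it is needed for the lower bound. The idea is to resample one randomly chosen linear combination of the rows of $G_n$. The following lemma implies that this changes any function of $G_n$ at least as much, up to a constant, as a Gaussian noise of variance $1/n$ in every entry.

\begin{lemma}\label{lem:tensor}
Let $u$ be uniformly distributed on $\Sph^{n-1}$ and let $j\in\N$. Then, as operators on $(\R^n)^{\otimes j}$,
\[
 I-\E\,(I-uu^\top)^{\otimes j}\ \succeq\ \tfrac15\min\{1,j/n\}\,I.
\]
\end{lemma}

\begin{proof}
For a matrix $M\in\R^{n\times n}$, let $M^{[j]}$ be the sum of the $j$ operators that apply $M$ to one tensor factor. Put $N_u=(uu^\top)^{[j]}$. Then $Q_u=I-(I-uu^\top)^{\otimes j}$ is the orthogonal projection onto the range of $N_u$. Since $\E N_u=(j/n)I$, every unit vector $v$ satisfies
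\begin{equation}\label{eq:cs}
 (j/n)^2=\big(\E\ip{Q_uv}{N_uv}\big)^2\le\E|Q_uv|^2\cdot\E|N_uv|^2.
\end{equation}
Let $L_{ab}=(e_ae_b^\top)^{[j]}$, so that $N_u=\sum_{a,b}u_au_bL_{ab}$ and $\sum_aL_{aa}=jI$. From
\[
 \E[u_au_bu_{a'}u_{b'}]=\frac{\delta_{ab}\delta_{a'b'}+\delta_{aa'}\delta_{bb'}+\delta_{ab'}\delta_{ba'}}{n(n+2)}
\]
we obtain
\[
 n(n+2)\,\E|N_uv|^2=j^2+\sum_{a,b}|L_{ab}v|^2+\sum_{a,b}\ip{L_{ab}v}{L_{ba}v}\le j^2+2\sum_{a,b}|L_{ab}v|^2.
\]
The operator $\sum_{a,b}L_{ba}L_{ab}$ is the sum of $jnI$ and of $j(j-1)$ operators that exchange two tensor factors. Therefore $\sum_{a,b}|L_{ab}v|^2\le jn+j^2$ and $\E|N_uv|^2\le(3j^2+2jn)/n^2$. Now \eqref{eq:cs} gives $\E|Q_uv|^2\ge j/(3j+2n)$, which implies the claim.
\end{proof}

\begin{prop}\label{prop:step}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $\mathcal P$ be monotone, $p_n=\PP[E_n\in\mathcal P]$, and $q=\min\{p_n,1-p_n\}>0$ for some $n\in\N$. Then
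\[
 p_{n-1}-p_n\ge c_0\,q\,\min\Big\{1,\sqrt{\ln(1/q)/n}\Big\}.
\]
\end{prop}

\begin{proof}
Write $G=G_n$ and let $f(G)$ be the indicator of the event $\ker G\in\mathcal P$. Let $u$ be uniform on $\Sph^{n-1}$ and let $z\in\R^m$ be standard Gaussian, with $G,u,z$ independent. Then
\[
 G'=(I-uu^\top)G+uz^\top
\]
is again a standard Gaussian matrix. The kernel of $(I-uu^\top)G$ has the law of $E_{n-1}$, and it contains both $\ker G$ and $\ker G'$. By monotonicity,
\[
 p_{n-1}\ge\PP[f(G)=1\text{ or }f(G')=1]=p_n+\PP[f(G)=1,\,f(G')=0].
\]

Let $f=\sum_jf_j$ be the expansion into Hermite polynomials, grouped by the degree $j$. We identify $f_j$ with a symmetric tensor in $(\R^n\otimes\R^m)^{\otimes j}$. For fixed $u$, the conditional expectation given $(I-uu^\top)G$ acts on $f_j$ by applying $I-uu^\top$ to each of the $j$ factors $\R^n$, see \cite[Chapter~4]{Ja97}. Lemma~\ref{lem:tensor} yields
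\begin{align*}
 \PP[f(G)=1,\,f(G')=0]&=\E f(G)^2-\E f(G)f(G')\ge\frac15\sum_j\min\{1,j/n\}\,\|f_j\|_{L_2}^2\\
 &\ge\frac15\sum_j\big(1-(1-1/n)^j\big)\|f_j\|_{L_2}^2=\frac15\,\PP[f(G)=1,\,f(G'')=0],
\end{align*}
where $G$ and $G''$ are $\rho$-correlated with $\rho=1-1/n$.

The last probability does not change if we replace $f$ by $1-f$. By Borell's inequality, it is at least
\[
 \PP\big[\xi>a,\ \rho\xi+\sqrt{1-\rho^2}\,\zeta\le a\big],
\]
where $\xi,\zeta$ are independent standard Gaussian variables and $a\ge0$ is defined by $\PP[\xi>a]=q$. Since $1-\rho^2\ge1/n$, this event occurs if $a<\xi\le a+n^{-1/2}$ and $\zeta\le-1$. The hazard rate of the Gaussian distribution is increasing, and its value $h$ at $a$ satisfies $h\ge c\sqrt{\ln(1/q)}$. Hence
\[
 \PP[a<\xi\le a+n^{-1/2}]\ge q\big(1-e^{-h/\sqrt n}\big)\ge c\,q\min\Big\{1,\sqrt{\ln(1/q)/n}\Big\}. \qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:transition}]
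For $n\ge n_*$ put $\lambda_n=\ln(1/p_n)\in[\ln2,\infty]$. If $n>n_*$ and $\lambda_n\le n$, then Proposition~\ref{prop:step} gives $\lambda_n-\lambda_{n-1}\ge\frac{c_0}2\sqrt{\lambda_n/n}$. Thus, for all $n>n_*$,
\[
 \sqrt{\lambda_n}\ge\min\Big\{\sqrt n,\ \sqrt{\lambda_{n-1}}+\frac{c_0}{4\sqrt n}\Big\}.
\]
By induction, $\sqrt{\lambda_n}\ge\frac{c_0}4(\sqrt n-\sqrt{n_*})$.

For $n<n_*$ put $\lambda_n=\ln(1/(1-p_n))\in[\ln2,\infty]$. If $n\ge1$ and $\lambda_n\le n_*$, then Proposition~\ref{prop:step} gives $\lambda_{n-1}\ge\lambda_n+c_0\sqrt{\lambda_n/n_*}$. Since $\lambda_{n-1}\ge\lambda_n\ge\ln2$, we obtain for all $1\le n<n_*$ that
\[
 \sqrt{\lambda_{n-1}}\ge\min\Big\{\sqrt{n_*},\ \sqrt{\lambda_n}+\frac{c_0}{4\sqrt{n_*}}\Big\}.
\]
By downward induction, $\sqrt{\lambda_n}\ge\frac{c_0}4(n_*-n)/\sqrt{n_*}\ge\frac{c_0}4(\sqrt{n_*}-\sqrt n)$.
\end{proof}

\subsection{The Lower Bound}

The classical way to find an intersection point is the second moment method with a fixed measure on $T$. This fails already for a small cap in high dimension. Its points are almost parallel, and the intersection occurs at exceptional points that depend on the subspace.

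We therefore reduce the dimension in two steps. First we map $T$ to $\R^k$ by a Gaussian matrix $\Gamma$, where $k$ is a small multiple of $D(T)$. We use optimal transport to select a random point of $T$ that is correlated with $\Gamma$, and we show that the direction of its image is spread out at all scales. Then we apply the second moment method in $\R^k$. This gives an intersection with probability at least $ce^{-\delta n}$ for a small $\delta$, which is enough in view of Theorem~\ref{thm:transition}.

We begin with a Frostman lemma for the Gaussian width. The use of weighted covers and of the Hahn--Banach theorem follows Howroyd \cite{Ho95}.

\begin{lemma}\label{lem:frostman}
There is an absolute constant $L\ge1$ with the following property. If $N\in\N$ and $4N<D(T)$, then there is a probability measure $\mu$ on $T$ such that
\[
 \mu(A)\le\big(L\,w(A)/\sqrt N\big)^N\qquad\text{for all Borel sets }A\subseteq T.
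\]
\end{lemma}

\begin{proof}
Put $\varrho(A)=\diam A+w(A)/\sqrt N$. For a continuous function $f\colon T\to\R$, let
\[
 P(f)=\inf\Big\{\sum_ia_i\,\varrho(A_i)^N\colon\ \sum_ia_i\mathbf 1_{A_i}\ge f\Big\},
\]
where the infimum runs over finite families of weights $a_i>0$ and nonempty sets $A_i\subseteq T$.

\emph{Step 1.} We show that $P(1)\ge\theta^N$ for a small absolute constant $\theta>0$. Assume that $\sum_ia_i\mathbf 1_{A_i}\ge1$ on $T$ and $\sum_ia_i\varrho(A_i)^N<\theta^N$. For $j\ge0$ put $t_j=2^{1-j}\theta$, and say that $A_i$ has class $j$ if $t_j/2<\varrho(A_i)\le t_j$. The sets of class $j$ have total weight at most $2^{jN}$. The sets with $\varrho(A_i)>t_0$ have total weight less than $1/2$, and those with $\varrho(A_i)=0$ are single points. Apart from these finitely many points, $T$ is thus the union of the sets
\[
 T_j=\big\{x\in T\colon\text{the sets of class $j$ containing $x$ have total weight at least }2^{-j-2}\big\}.
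\]
No set of class $j$ contains two points at a distance larger than $t_j$. By taking a maximal separated subset, we can therefore cover $T_j$ by at most
\[
 M_j=2^{jN+j+2}\le4^{(j+1)N}
\]
sets of the form $B=T_j\cap B(x_0,t_j)$. For such a set $B$ and $\lambda>0$ we have
\[
 \exp\Big(\lambda\sup_{x\in B}\ip g{x-x_0}\Big)\le2^{j+2}\sum_ia_i\exp\Big(\lambda\sup_{x\in A_i}\ip g{x-x_0}\Big),
\]
where we sum over the sets of class $j$ that meet $B$. These sets lie in $B(x_0,2t_j)$ and have width at most $t_j\sqrt N$. Jensen's inequality and Gaussian concentration give
\[
 \lambda\, w(B)\le\ln M_j+\lambda t_j\sqrt N+2\lambda^2t_j^2 .
\]
Optimizing over $\lambda$, we get $w(B)\le5t_j\sqrt{(j+1)N}$. Consequently,
\[
 w_{4N}(T)\le\sum_{j\ge0}M_j^{1/(4N)}\cdot5t_j\sqrt{(j+1)N}\le10\,\theta\sqrt N\sum_{j\ge0}2^{(1-j)/2}\sqrt{j+1}.
\]
For small $\theta$ this is less than $\sqrt{4N}$, which contradicts $4N<D(T)$.

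\emph{Step 2.} The functional $P$ is sublinear. By the Hahn--Banach theorem, there is a linear functional $\Lambda\le P$ with $\Lambda(1)=P(1)$. It is positive, because $P(f)=0$ for $f\le0$. Thus $\Lambda/P(1)$ is represented by a probability measure $\mu$ on $T$. We apply $\Lambda\le P$ to a continuous function with values in $[0,1]$ that equals one on $A$ and vanishes outside its $\eta$-neighbourhood. Letting $\eta\to0$, we get $\mu(A)\le(\varrho(A)/\theta)^N$. Finally, by Sudakov's inequality, $A$ is covered by $2^N$ closed sets $A'\subseteq\overline A$ with $\varrho(A')\le Cw(A)/\sqrt N$. This proves the lemma.
\end{proof}

Until the end of the proof of Proposition~\ref{prop:lower}, we fix an integer $k\ge20$, a number $K\ge200$, and a probability measure $\mu$ on $T$ such that
\begin{equation}\label{eq:spread}
 \mu(A)\le\Big(\frac{w(A)}{K\sqrt k}\Big)^k\qquad\text{for all Borel sets }A\subseteq T.
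\end{equation}
Let $\varphi$ be the convex function from Brenier's theorem, so that $x=\nabla\varphi(g)$ has law $\mu$. Couplings of a Gaussian process with a random index of prescribed law go back to Fernique \cite{Fe76}. The next lemma shows that the optimal coupling makes $x$ correlated with $g$ inside every small ball. This allows us to use one coupling for all scales.

\begin{lemma}\label{lem:transport}
Let $x_0\in\R^m$ and $r,\tau>0$. For every Borel set $B\subseteq T\cap B(x_0,r)$, the point $x=\nabla\varphi(g)$ satisfies
\[
 \PP\big[x\in B,\ \ip g{x-x_0}\le\tau\big]\le\Big(\frac{2\tau}{K\sqrt k}\Big)^k+\exp\Big(-\frac{\tau^2}{2r^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $\varphi^*$ be the Legendre transform of $\varphi$. Then $\ip gv-\varphi^*(v)\le\varphi(g)$ for all $v$, with equality for $v=x$. We may assume $\mu(B)>0$, so that $\varphi^*$ is finite at some point of $B$. The function
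\[
 \Psi(g)=\sup_{v\in B}\big(\ip g{v-x_0}-\varphi^*(v)\big)
\]
is then finite and $r$-Lipschitz. If $x\in B$, the supremum is attained at $v=x$. Consider the deterministic set
\[
 A=\{v\in B\colon\varphi^*(v)\le2\tau-\E\Psi\}.
\]
For $v\in A$ we have $\ip g{v-x_0}\le\Psi(g)-\E\Psi+2\tau$, and so $w(A)\le2\tau$. By \eqref{eq:spread}, the probability of $x\in A$ is bounded by the first term of the claim. If $x\in B\setminus A$ and $\ip g{x-x_0}\le\tau$, then
\[
 \Psi(g)=\ip g{x-x_0}-\varphi^*(x)<\E\Psi-\tau.
\]
By Gaussian concentration, the probability of this is bounded by the second term.
\end{proof}

We now select the random point. Let $\Gamma\in\R^{k\times m}$ and $z\in\R^m$ be standard Gaussian and let $u$ be uniform on $\Sph^{k-1}$, all three independent. Put
\begin{equation}\label{eq:selection}
 g=\frac{\Gamma^\top u+z}{\sqrt2},\qquad x=\nabla\varphi(g),\qquad y=\Gamma x.
\end{equation}
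The vector $g$ is standard Gaussian. Given $u$ and $g$, the matrix $\Gamma$ has mean $ug^\top/\sqrt2$, and its columns are independent Gaussian vectors with covariance $I-uu^\top/2$. Hence, if $h\in\R^m$ is a function of $g$ and $t>0$, Gaussian concentration gives
\begin{equation}\label{eq:noise}
 \PP\Big[\big|\Gamma h-\ip gh\,u/\sqrt2\big|>(1+t)\sqrt k\,|h|\Big]\le e^{-t^2k/2}.
\end{equation}

A \emph{scale} is a number $s=2^{-l}$ with an integer $l\ge l_0$, where $l_0$ is a sufficiently large absolute constant. At scale $s$, we call a point $v\in T$ \emph{heavy} if $\mu(B(v,s^3))\ge s^{k/2}$, and \emph{light} otherwise. We choose a maximal set of heavy points $x_i$ with mutual distances larger than $2s^3$. There are at most $s^{-k/2}$ of them. We partition the heavy points into Borel sets $B_i\subseteq B(x_i,2s^3)$. These points and sets depend on $s$, but they are not random.

Let $\mathcal G$ be the event that the following two conditions hold.
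\begin{enumerate}
\item[(G1)] We have $\ip gx\ge K\sqrt k/4$ and $|y-\ip gx\,u/\sqrt2|\le2\sqrt k$.
\item[(G2)] For every scale $s$ and every $i$ with $x\in B_i$, we have
\[
 |\Gamma x_i|\le\frac{\sqrt k}s,\qquad\ip g{x-x_i}\ge s\sqrt k,\qquad\Big|\Gamma(x-x_i)-\frac{\ip g{x-x_i}}{\sqrt2}\,u\Big|\le2s^2\sqrt k.
\]
\end{enumerate}

\begin{lemma}\label{lem:good}
We have $\PP[\mathcal G]\ge1/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:transport} with $B=T$, $x_0=0$ and $r=1$, and by \eqref{eq:noise}, condition (G1) fails with probability at most $2^{-k}+e^{-K^2k/32}+e^{-k/2}$.

Now fix a scale $s$. We treat the first two inequalities in (G2) by a union bound over $i$, using Gaussian concentration and Lemma~\ref{lem:transport}. For the third one we use \eqref{eq:noise}, with $h=x-x_i$ if $x\in B_i$ and $h=0$ if $x$ is light. The probability of a failure is at most
\[
 s^{-k/2}\Big(e^{-(1/s-1)^2k/2}+(2s/K)^k+e^{-k/(8s^4)}\Big)+e^{-(1/s-1)^2k/2}\le4s^{k/2}.
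\]
Since $k\ge20$, the sum of all these probabilities is less than $1/2$.
\end{proof}

Let $(u',z')$ be a further independent copy of $(u,z)$. We define $g',x',y'$ and $\mathcal G'$ as above, with the \emph{same} matrix $\Gamma$. On $\mathcal G\cap\mathcal G'$, the vectors $y$ and $y'$ are nonzero by (G1), and we denote the sine of their angle by
\[
 \sigma=\dist(y',\R y)/|y'|.
\]

\begin{lemma}\label{lem:angles}
For every scale $s$, we have $\PP[\mathcal G\cap\mathcal G'\cap\{\sigma\le s^6\}]\le s^{k/10}$.
\end{lemma}

\begin{proof}
Let $\alpha\in[0,\pi/2]$ be the angle between the lines $\R x$ and $\R x'$. We cover the event in question by four cases. Note that $u'$ is independent of $(\Gamma,y)$.

\emph{Case 1: $x$ or $x'$ is heavy.} By symmetry, it suffices to consider $x'\in B_i$. By (G2), we can write
\[
 y'=\Gamma x_i+bu'+e\qquad\text{with}\quad|\Gamma x_i|\le\sqrt k/s,\quad b\ge s\sqrt{k/2},\quad|e|\le2s^2\sqrt k.
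\]
Let $V_i$ be the span of $y$ and $\Gamma x_i$. Then
\[
 b\,\dist(u',V_i)\le|e|+s^6|y'|\le2|e|+s^5\sqrt k+s^6b,
\]
and so $\dist(u',V_i)\le8s$. By \eqref{eq:plane} and a union bound over $i$, this case has probability at most $2s^{-k/2}(8s)^{k-2}$.

\emph{Case 2: $|y'|>\sqrt k/s$.} By (G1), the sine of the angle between $y'$ and $u'$ is at most $2s$. Thus $\dist(u',\R y)\le2s+s^6\le3s$. By \eqref{eq:plane}, this has probability at most $(3s)^{k-2}$.

\emph{Case 3: $|y'|\le\sqrt k/s$ and $\alpha>s^4$.} Here we have $\dist(y',\R y)\le s^5\sqrt k$. We condition on $u,u',g,g'$, which fixes $x$ and $x'$. By \eqref{eq:selection}, the columns of $\Gamma$ are then independent Gaussian vectors with the common covariance
\[
 (I+uu^\top+u'u'^\top)^{-1}\succeq I/3.
\]
Let $h$ be the component of $x'$ orthogonal to $x$, so that $|h|=\sin\alpha\ge s^4/2$. The vector $\Gamma h$ is conditionally independent of $y=\Gamma x$. Given also $y$, its projection onto $y^\perp$ has a density bounded by $(C/|h|)^{k-1}$. The norm of this projection is $\dist(y',\R y)$. Hence this case has probability at most $(Cs)^{k-1}$.

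\emph{Case 4: $x$ and $x'$ are light and $\alpha\le s^4$.} This would clearly be unlikely if $x$ and $x'$ were independent. To handle their dependence, we combine the random hyperplane partitions of \cite{Ch02} with hypercontractivity, as is done in the study of hashing \cite{MNP07}.

Take $J=k/s^4$ standard Gaussian vectors $h_1,\dots,h_J\in\R^m$, independent of each other and of everything else. Call two points $v,v'$ equivalent if the sign patterns of $(\ip{h_j}v)_{j\le J}$ and $(\ip{h_j}{v'})_{j\le J}$ are equal or opposite. If the lines through $v$ and $v'$ enclose the angle $a\in[0,\pi/2]$, this has probability
\[
 (1-a/\pi)^J+(a/\pi)^J\in\big[e^{-Ja},\,2e^{-Ja/\pi}\big].
\]
This is at least $e^{-k}$ for $a\le s^4$, and at most $s^{k/2}$ for $a>s^3/2$.

Let $Q$ run through the equivalence classes of the set of light points. The points whose line encloses an angle of at most $s^3/2$ with $\R v$ lie in the two balls $B(\pm v,s^3/2)$. If such a ball contains a light point, then its measure is less than $s^{k/2}$. It follows that
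\[
 \E\sum_Q\mu(Q)^2\le3s^{k/2}.
\]
Given $u$ and $u'$, the vectors $g$ and $g'$ are $\rho$-correlated with $\rho=\ip u{u'}/2$. By hypercontractivity and H\"older's inequality,
\[
 e^{-k}\,\PP[x,x'\text{ light},\ \alpha\le s^4]\le\E\sum_Q\mu(Q)^{4/3}\le\Big(\E\sum_Q\mu(Q)^2\Big)^{1/3}.
\]
So this case has probability at most $2e^ks^{k/6}$.

Since $k\ge20$, the sum of the four bounds is at most $C^ks^{k/6}$. This is at most $s^{k/10}$ if $l_0$ is large enough.
\end{proof}

We can now apply the energy method of Kaufman and Mattila in $\R^k$.

\begin{prop}\label{prop:lower}
There is an absolute constant $c_1>0$ such that \eqref{eq:spread} implies
\[
 \PP[E_n\cap T\ne\emptyset]\ge\frac1{16}\exp\Big(-\frac{5000\,n}{K^2}\Big)\qquad\text{for all }1\le n\le c_1k.
\]
\end{prop}

\begin{proof}
\emph{Step 1.} We show that
\begin{equation}\label{eq:energy}
 \mathcal I:=\E\big[\mathbf 1_{\mathcal G\cap\mathcal G'}\,\sigma^{-n}\big]\le4\exp(5000\,n/K^2).
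\end{equation}
Condition (G1) implies $\big|y/|y|-u\big|\le23/K$. On $\mathcal G\cap\mathcal G'$, the cosine $\kappa$ of the angle between $y$ and $y'$ thus satisfies $|\kappa|\le|\ip u{u'}|+46/K$. If $|\ip u{u'}|\le1/4$, then $|\kappa|\le1/2$ and
\[
 \sigma^{-n}=(1-\kappa^2)^{-n/2}\le e^{n\kappa^2}\le\exp\big(2n\ip u{u'}^2+5000\,n/K^2\big).
\]
By \eqref{eq:sphere}, this part contributes at most $2\exp(5000\,n/K^2)$ to $\mathcal I$ if $n\le k/8$. By \eqref{eq:sphere} and Lemma~\ref{lem:angles}, the part with $|\ip u{u'}|>1/4$ contributes at most
\[
 2e^{-k/32}\,2^{6l_0n}+\sum_{l\ge l_0}2^{6(l+1)n}\,2^{-lk/10}.
\]
This is at most $2$ if $1\le n\le c_1k$ and $c_1$ is small enough. So \eqref{eq:energy} holds.

\emph{Step 2.} Let $U\in\R^{n\times k}$ be a standard Gaussian matrix, independent of everything else. By orthonormalizing the rows of $U$, we see that $\ker(U\Gamma)$ has the law of $E_n$. Let $\mathcal H$ be the event that $\ker(U\Gamma)$ meets $T$. For $\eta>0$, put
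\[
 Z_\eta=\E\bigg[\mathbf 1_{\mathcal G}\ \eta^{-n}\exp\Big(-\frac{|Uy|^2}{2\eta^2|y|^2}\Big)\ \bigg|\ U,\Gamma\bigg].
\]
Integrating over $U$ first, we find
\[
 \E Z_\eta=(1+\eta^2)^{-n/2}\,\PP[\mathcal G],\qquad
 \E Z_\eta^2=\E\Big[\mathbf 1_{\mathcal G\cap\mathcal G'}\big((1+\eta^2)^2-\kappa^2\big)^{-n/2}\Big]\le\mathcal I.
\]
Outside $\mathcal H$, the ratio $|U\Gamma v|/|\Gamma v|$ is bounded away from zero for $v$ in the compact set $T$, and so $Z_\eta\to0$ as $\eta\to0$. The variables $Z_\eta$ are bounded in $L_2$ and hence uniformly integrable. Therefore
\[
 \frac12\le\PP[\mathcal G]=\lim_{\eta\to0}\E[Z_\eta\mathbf 1_{\mathcal H}]\le\sqrt{\mathcal I\cdot\PP[\mathcal H]}.
\]
The claim now follows from \eqref{eq:energy}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Both upper bounds follow from Proposition~\ref{prop:upper}.

Since $n_*(T)\ge1$, it suffices to prove $n_*(T)\ge cD(T)$ when $D(T)$ is larger than a suitable absolute constant. Let $c_2$ be the constant from Theorem~\ref{thm:transition}, and fix $K\ge200$ such that $5000/K^2\le c_2/8$. Put
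\[
 N=\lceil D(T)/4\rceil-1,\qquad k=\lfloor N/(LK)^2\rfloor,\qquad n=\lfloor c_1k\rfloor.
\]
The measure from Lemma~\ref{lem:frostman} satisfies \eqref{eq:spread}, because $L/\sqrt N\le1/(K\sqrt k)$, $k\le N$ and $\mu(A)\le1$. Proposition~\ref{prop:lower} gives
\[
 \PP[E_n\cap T\ne\emptyset]\ge e^{-c_2n/8}/16.
\]
If we had $n_*(T)\le n/4$, then Theorem~\ref{thm:transition} would bound the same probability by $e^{-c_2n/4}$. For large $D(T)$ this is a contradiction. Thus $n_*(T)>n/4\ge cD(T)$.

Finally, Theorem~\ref{thm:transition} shows that a random subspace of codimension at most $n_*(T)/4$ misses $T$ with probability at most $e^{-c_2n_*(T)/4}$. This is the remaining claim.
\end{proof}

\subsection{Corollaries}

\begin{proof}[\bf Proof of Corollary~\ref{cor:info}]
The pairs $(x,x')\in F\times F$ with $d(S(x),S(x'))\ge\eps$ form a nonempty compact set that avoids the diagonal. Hence $T_\eps$ is nonempty and compact. We have $\diam(N)\ge\eps$ if and only if $\ker N$ meets $T_\eps$. Thus $n(\eps)=n_*(T_\eps)$, and we can apply Theorems~\ref{thm:main} and~\ref{thm:transition}.
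\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:comparison}]
By the Sudakov--Fernique inequality \cite{Ve18}, an $L$-Lipschitz mapping increases the Gaussian width of a set by a factor of at most $L$. For $n\ge L^2D(T)$ we get
\[
 w_n(T')\le L\,w_n(T)\le L\sqrt{D(T)}\le\sqrt n.
\]
So $D(T')\le2L^2D(T)$, and (a) follows from Theorem~\ref{thm:main}. For (b), we insert the bound $D(T_\eps)\le Cn(\eps)$ from Corollary~\ref{cor:info} into Proposition~\ref{prop:upper}.
\end{proof}

\section{An alternative approach for linear problems}\label{sec:linear}

\noindent
For linear problems, one can reduce the lower bound to the known result on convex cones. This loses a constant factor in the accuracy. In return, it shows that a cover by a single set is enough, whatever the norm in which the error is measured.

Let $F\subseteq\R^m$ be compact, convex and symmetric, and let $\|\cdot\|$ be a seminorm on $\R^m$. The section $F\cap E_n$ has radius at least $\eps>0$ in this seminorm if and only if $E_n$ meets
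\[
 T(\eps)=\big\{x/|x|\colon x\in F,\ \|x\|\ge\eps\big\}.
\]

\begin{prop}\label{prop:linear}
If $T(\eps)$ is nonempty, then
\[
 c\,w\big(T(8\eps)\big)^2\le n_*\big(T(\eps)\big)\le C\Big(1+w\big(T(\eps)\big)^2\Big).
\]
\end{prop}

\begin{proof}
The upper bound is Gordon's. For the lower bound we use the following consequence of \cite[Theorem~7.1]{ALMT14}. Every closed convex cone $\mathcal C$ has a statistical dimension $\delta\ge w(\mathcal C\cap\Sph^{m-1})^2$, and $\PP[E_n\cap\mathcal C=\{0\}]\le4e^{-c\delta}$ for $n\le\delta/2$. With $n=n_*(T(\eps))$, it follows that
\begin{equation}\label{eq:cones}
 w(\mathcal C\cap\Sph^{m-1})\le C\sqrt n\qquad\text{whenever}\qquad\mathcal C\cap\Sph^{m-1}\subseteq T(\eps).
\end{equation}

Fix a matrix $M\in\R^{n\times m}$ whose kernel misses $T(\eps)$, and put $B=\{x\in F\colon\|x\|\le8\eps\}$. By comparing volumes, we can cover $M(B)$ by at most $33^n$ sets $Mx_i+M(B)/16$ with $x_i\in B$. Every $x\in B$ is thus of the form $x=x_i+b/16+e$ with $b\in B$ and $e\in3F\cap\ker M$. Since $\|e\|\le3\eps$, the set $B$ is covered by the compact convex sets
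\[
 P_i=\{x\in F\colon\|x-x_i\|\le7\eps/2\}.
\]
We keep only those $P_i$ that contain a point with $\|x\|=8\eps$. All their points satisfy $\|x\|\ge\eps$, so \eqref{eq:cones} applies to the cones they generate. These cones cover $T(8\eps)$. By Gaussian concentration, the width of a union of $33^n$ subsets of the sphere exceeds the largest of their widths by at most $\sqrt{2n\ln33}$. Hence $w(T(8\eps))\le C\sqrt n$.
\end{proof}

For an ellipsoid with semi-axes $\sigma_1\ge\dots\ge\sigma_m$ and the Euclidean norm, splitting off the first $j$ coordinates gives
\[
 w\big(T(\eps)\big)\le\sqrt j+\frac1\eps\Big(\sum_{i>j}\sigma_i^2\Big)^{1/2}.
\]
Taking $j$ to be a small multiple of $n$, we recover the upper bound of \cite{HKNPU21} up to constants. Without convexity, Proposition~\ref{prop:linear} is false. If $F$ is the set of vectors in the Euclidean unit ball with at most $j$ nonzero entries and $\eps\le1$, then $w(T(\eps))^2$ is of order $j\ln(em/j)$, while $n_*(T(\eps))=j$.

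\begin{thebibliography}{99}

\bibitem{ALMT14} D.~Amelunxen, M.~Lotz, M.~B. McCoy and J.~A. Tropp, Living on the edge: phase transitions in convex programs with random data, \emph{Inf. Inference} 3 (2014), 224--294.

\bibitem{Bo85} C.~Borell, Geometric bounds on the Ornstein--Uhlenbeck velocity process, \emph{Z. Wahrsch. Verw. Gebiete} 70 (1985), 1--13.

\bibitem{Br91} Y.~Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991), 375--417.

\bibitem{Ch02} M.~Charikar, Similarity estimation techniques from rounding algorithms, \emph{Proc. 34th ACM STOC} (2002), 380--388.

\bibitem{Fe76} X.~Fernique, \'Evaluations de processus gaussiens compos\'es, in \emph{Probability in Banach Spaces}, Lecture Notes in Math. 526, Springer, 1976.

\bibitem{FKNP21} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021), 475--495.

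\bibitem{FK96} E.~Friedgut and G.~Kalai, Every monotone graph property has a sharp threshold, \emph{Proc. Amer. Math. Soc.} 124 (1996), 2993--3002.

\bibitem{GM97} A.~A. Giannopoulos and V.~D. Milman, On the diameter of proportional sections of a symmetric convex body, \emph{Internat. Math. Res. Notices} (1997), no.~1, 5--19.

\bibitem{Go88} Y.~Gordon, On Milman's inequality and random subspaces which escape through a mesh in $\R^n$, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317, Springer, 1988, 84--106.

\bibitem{GLTV26} O.~Gu\'edon, A.~E. Litvak, K.~Tatarko and B.-H. Vritsiou, On random diameters of convex bodies, arXiv:2609.24131.

\bibitem{HKNPU21} A.~Hinrichs, D.~Krieg, E.~Novak, J.~Prochno and M.~Ullrich, Random sections of ellipsoids and the power of random information, \emph{Trans. Amer. Math. Soc.} 374 (2021), 8691--8713.

\bibitem{HPS23} A.~Hinrichs, J.~Prochno and M.~Sonnleitner, Random sections of $\ell_p$-ellipsoids, optimal recovery and Gelfand numbers of diagonal operators, \emph{J. Approx. Theory} 293 (2023), 105919.

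\bibitem{Ho95} J.~D. Howroyd, On dimension and on the existence of sets of finite positive Hausdorff measure, \emph{Proc. London Math. Soc.} 70 (1995), 581--604.

\bibitem{Ja97} S.~Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{KU26} D.~Krieg and M.~Ullrich, Approximation of functions: optimal sampling and complexity, arXiv:2602.02066.

\bibitem{Le01} M.~Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001.

\bibitem{LMPV17} C.~Liaw, A.~Mehrabian, Y.~Plan and R.~Vershynin, A simple tool for bounding the deviation of random matrices on geometric sets, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2169, Springer, 2017, 277--299.

\bibitem{Ma95} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{Mc95} R.~J. McCann, Existence and uniqueness of monotone measure-preserving maps, \emph{Duke Math. J.} 80 (1995), 309--323.

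\bibitem{MNP07} R.~Motwani, A.~Naor and R.~Panigrahy, Lower bounds on locality sensitive hashing, \emph{SIAM J. Discrete Math.} 21 (2007), 930--935.

\bibitem{Mo26} J.~Mourtada, Quantitative characterization of Gaussian small ball probabilities, arXiv:2611.17071.

\bibitem{Ne73} E.~Nelson, The free Markoff field, \emph{J. Funct. Anal.} 12 (1973), 211--227.

\bibitem{OT18} S.~Oymak and J.~A. Tropp, Universality laws for randomized dimension reduction, with applications, \emph{Inf. Inference} 7 (2018), 337--446.

\bibitem{PP24} J.~Park and H.~T. Pham, A proof of the Kahn--Kalai conjecture, \emph{J. Amer. Math. Soc.} 37 (2024), 235--243.

\bibitem{Ro20} B.~Rossman, Thresholds in the lattice of subspaces of $\mathbb F_q^n$, in \emph{LATIN 2020: Theoretical Informatics}, Springer, 2020.

\bibitem{SU23} M.~Sonnleitner and M.~Ullrich, On the power of iid information for linear approximation, arXiv:2310.12740.

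\bibitem{St13} M.~Stojnic, Meshes that trap random subspaces, preprint, 2013.

\bibitem{Ve18} R.~Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\bibitem{We62} J.~G. Wendel, A problem in geometric probability, \emph{Math. Scand.} 11 (1962), 109--111.

\end{thebibliography}

\end{document}
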